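\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,cite,hyperref}

\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\oP}{\overline{\mathbb{P}}}
\newcommand{\oE}{\overline{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Invasion shape and mutual survival]{Invasion shape and mutual survival in the asymmetric multitype contact process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two results for the two-type contact process on $\Zd$ with equal death rates and supercritical birth rates $\lambda_1>\lambda_2$. First, a finite colony of the stronger type that survives inside a population of the weaker type has a deterministic asymptotic shape. Second, for $d\ge2$ and finitely many initial individuals, there is a threshold $\lambda_*<\lambda_1$ such that both types survive forever with positive probability if $\lambda_2>\lambda_*$, and with probability zero if $\lambda_2<\lambda_*$. In particular, the analogue of the H\"aggstr\"om--Pemantle conjecture is false for this process. The main tools are regeneration points that precede the hitting times, and the fact that the invasion speed tends to zero as $\lambda_2\uparrow\lambda_1$.
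\end{abstract}

\maketitle

\section{Introduction}

\subsection{The multitype contact process}
The multitype contact process $\{\xi_t\}_{t\ge0}$, introduced by Neuhauser \cite{Neu92}, is the Feller process on $\{0,1,2\}^{\Zd}$ in which a site $x$ makes the transitions
\[
i\to0\ \text{ at rate }1,\qquad 0\to i\ \text{ at rate }\lambda_i\,\#\{y:|y-x|=1,\ \xi_t(y)=i\},\qquad i=1,2.
\]
Here $|\cdot|$ is the $\ell^1$-norm. A site in state $0$ is empty, and a site in state $i$ holds an individual of type $i$. The two types interact only by competing for empty sites. If just one type is present, we recover the ordinary contact process \cite{Lig99}, whose critical value we denote by $\lambda_c$. We assume throughout that
\[
\lambda_c<\lambda_2<\lambda_1 .
\]
Thus either type is viable on its own, and type 1 is the stronger one. Let $S_i$ be the event that type $i$ is present at all times.

Neuhauser showed that type 1 drives out type 2 from translation-invariant initial laws containing type 1. Mountford, Barrios Pantoja and Valesin \cite{MBV19} proved that $\P(S_1)>0$ even if there is a single type 1 individual at the start, and that on $S_1$ type 2 is eventually absent from a ball of linearly growing radius. They deduced a complete convergence theorem. These results determine what is seen in a fixed window. They do not tell whether the invasion has an asymptotic speed or shape, or whether a finite population can retain both types forever. We address these two questions.

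\subsection{Graphical construction and growth in empty space}
All processes are built from the same independent Poisson processes on $\Zd\times\R$. Each site carries \emph{death marks} at rate $1$. Each ordered pair of neighbours carries \emph{common arrows} at rate $\lambda_2$, along which either type can give birth, and \emph{selective arrows} at rate $\lambda_1-\lambda_2$, reserved for type 1. A \emph{$1$-path} moves forward in time, avoids death marks, and may jump along arrows of either kind. A \emph{$2$-path} is a $1$-path that uses only common arrows.

Let $\zeta^i_t$ and $\zeta^{i,x}_t$ be the sets of sites reached at time $t$ by $i$-paths from $\Zd\times\{0\}$ and from $(x,0)$, respectively. These are ordinary contact processes with rate $\lambda_i$. Type $i$ is always contained in $\zeta^i_t$. We say that it \emph{saturates} a set $D$ at time $t$ if $\xi_t=i$ on $\zeta_t^i\cap D$. Since $\zeta^2_t\subset\zeta^1_t$, a set saturated by type 1 contains no type 2.

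Write $o$ for the origin. The one-type shape theorem \cite{DG82,BG90,GM12} provides, for each $\lambda>\lambda_c$, the unit ball $D(\lambda)$ of a norm with the following property. Put $D_i=D(\lambda_i)$. For every $\eps>0$, almost surely on survival of $\zeta^{i,o}$,
\begin{equation}\label{eq:oneshape}
\zeta^i_t\cap(1-\eps)tD_i\ \subset\ \zeta^{i,o}_t\ \subset\ (1+\eps)tD_i\qquad\text{for all large }t.
\end{equation}
We write $\mu_i$ for the norm with unit ball $D_i$. Speeding up time by a factor $\lambda'/\lambda$ and then deleting the surplus death marks shows that
\begin{equation}\label{eq:scaling}
D(\lambda)\subset(\lambda/\lambda')D(\lambda'),\qquad\lambda_c<\lambda<\lambda'.
\end{equation}
So in empty space type 1 is strictly faster than type 2 in every direction.

\subsection{Results}
Call $\xi_0$ an \emph{invasion configuration} if it arises by placing type 1 on a given finite non-empty set, either in the configuration $\xi\equiv2$ or in a sample from the upper invariant measure of type 2. Our first result strengthens the linear growth of \cite{MBV19} to a shape theorem. For the biased voter model, which has no empty sites, the corresponding statement is due to Bramson and Griffeath \cite{BrG80}.

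\begin{theorem}[Invasion shape]\label{thm:shape}
Let $d\ge1$. There is a norm on $\R^d$ whose unit ball $D_{12}=D_{12}(\lambda_1,\lambda_2)$ has the following property. For every invasion configuration and every $\eps>0$, almost surely on $S_1$, for all large $t$,
\begin{enumerate}
\item[(i)] type 1 saturates $(1-\eps)tD_{12}$ at time $t$;
\item[(ii)] $\{x:\xi_t(x)=1\}\subset(1+\eps)tD_{12}$.
\end{enumerate}
Assertion (i) holds for arbitrary initial configurations.
\end{theorem}

As $\zeta_t^1$ has no macroscopic holes, the set $t^{-1}\{x:\xi_t(x)=1\}$ converges to $D_{12}$ in the Hausdorff distance. Our second result shows that the fate of a finite population is governed by a comparison of $D_{12}$ with $D_2$.

\begin{theorem}[Mutual survival]\label{thm:mutual}
Let $d\ge2$ and $\lambda_1>\lambda_c$, and set
\[
\lambda_*=\inf\{\lambda_2\in(\lambda_c,\lambda_1):D_{12}(\lambda_1,\lambda_2)\subset D(\lambda_2)\}.
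\]
Then $\lambda_*<\lambda_1$. If $\xi_0$ has finitely many individuals and contains both types, then
\[
\P(S_1\cap S_2)>0\ \text{ for }\lambda_2\in(\lambda_*,\lambda_1),\qquad
\P(S_1\cap S_2)=0\ \text{ for }\lambda_2\in(\lambda_c,\lambda_*).
\]
If $d\ge3$ and $\lambda_1$ is large enough, then $\lambda_*>\lambda_c$, so that both regimes occur.
\end{theorem}

\subsection{Outline of proof and regeneration points}
The least favourable start for type 1 is a single individual at $o$, with type 2 everywhere else. For this initial configuration, let
\[
\rho=\P(S_1)>0,\qquad\oP=\P(\,\cdot\mid S_1),\qquad t(x)=\inf\{s\ge0:\xi_s(x)=1\}.
\]
To obtain subadditivity of $t$, one would like to restart from this configuration at $(z,t(z))$. However, the restarted colony may die. For the ordinary contact process, Garet and Marchand \cite{GM12} overcame this obstacle with essential hitting times. Heydenreich, Hirsch and Valesin \cite{HHV18} compared these with the usual hitting times by testing for survival on a sequence of shells around $z$. We adapt their shell argument to obtain a regeneration point close to $z$ and no later than $t(z)$.

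\begin{proposition}\label{prop:regen}
There are $C,c>0$ such that the following holds for all $z\in\Zd$ and all integers $n\ge1$. There is an event $G\subset S_1$ with $\oP(G^c)\le C\exp(-n^c)$, and on $G$ a random point $(Z,U)$ with
\[
\xi_U(Z)=1,\qquad U\le t(z),\qquad|Z-z|\le n^3.
\]
Given $G$, the graphical construction after time $U$, seen from $(Z,U)$, has law $\oP$ and is independent of $(Z,U)$.
\end{proposition}

Theorem~\ref{thm:shape} then follows by a second moment argument. For Theorem~\ref{thm:mutual}, suppose that type 2 has surrounded type 1. It then occupies an annulus, with inner boundary near $t\,\partial D_{12}$ and outer boundary near $t\,\partial D_2$. If $D_{12}$ lies in the interior of $D_2$, this annulus can persist forever. If $D_{12}$ sticks out of $D_2$, type 1 breaks through, runs around type 2 in empty space, and closes in on it. The next result guarantees that the first situation does arise.

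\begin{proposition}\label{prop:weak}
For fixed $\lambda_1$, the diameter of $D_{12}(\lambda_1,\lambda_2)$ tends to $0$ as $\lambda_2\uparrow\lambda_1$.
\end{proposition}

\subsection{Discussion and open problems}
\subsubsection{The two-type Richardson model}
Without deaths, the process becomes the two-type Richardson model. H\"aggstr\"om and Pemantle \cite{HP98} conjectured that in this model two types with different rates cannot both grow without bound. They proved this for all but countably many ratios of the rates \cite{HP00}; see also \cite{GM08}. A proof for all ratios in $d=2$ is given in the recent preprint \cite{AEK26}. Our argument for $\lambda_2<\lambda_*$ uses the encircling strategy of \cite{HP00}.

Theorem~\ref{thm:mutual} shows that deaths change the answer on a whole interval of rates. The reason is that a surrounded colony keeps growing, but slowly. This does not contradict \cite{Neu92,MBV19}, because on $S_1$ the weaker type still leaves every bounded set.

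\subsubsection{The location of the threshold}
We do not decide the case $\lambda_2=\lambda_*$. We expect $\lambda_*>\lambda_c$ for all $d\ge2$ and $\lambda_1>\lambda_c$, but prove it only for large $\lambda_1$ and under the condition
\begin{equation}\label{eq:cond}
2d\lambda_c\cosh1<d+1.
\end{equation}
Known bounds give \eqref{eq:cond} for $d\ge3$. In the plane it would follow from $\lambda_c<0.486$. Simulations give $\lambda_c\approx0.412$, but we know of no sufficient rigorous bound.

\subsection{Organization of the paper}
Section~\ref{sec:regen} collects the estimates we quote and proves Proposition~\ref{prop:regen}. Theorem~\ref{thm:shape} is derived from it in Section~\ref{sec:shape}. Sections~\ref{sec:weak} and~\ref{sec:mutual} contain the proofs of Proposition~\ref{prop:weak} and Theorem~\ref{thm:mutual}.

\section{Proof of Proposition~\ref{prop:regen}}\label{sec:regen}

The shell argument needs two inputs: a colony that dies does so quickly, and a colony that survives reaches every site. We first derive quantitative forms of both from an estimate in \cite{MBV19}.

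We write $B(x,r)$ for the closed $\ell^1$-ball and $B(r)=B(o,r)$. The constants $C,c>0$ may change from line to line. A quantity is \emph{negligible in $u$} if it is at most $C\exp(-u^c)$.

\subsection{Basic estimates}
The following properties are checked one mark at a time.
\begin{enumerate}
\item[(G1)] Each type $i$ individual has a \emph{line of descent}. This is an $i$-path from time $0$, occupied by type $i$, whose jumps all land on sites that were empty just before.
\item[(G2)] An $i$-path that starts at a type $i$ individual and never meets the other type is occupied by type $i$ throughout. If $\xi_0$ has no empty sites, then all sites of $\zeta^2_t$ are occupied at time $t$.
\item[(G3)] The dynamics preserves the coordinatewise order given by $2\prec0\prec1$. Turning common arrows into selective ones increases the process in this order.
\end{enumerate}
Let $\xi^{x,s}$ be the process started at time $s$ with type 1 at $x$ and type 2 elsewhere. By (G3), $\xi_s(x)=1$ implies $\xi_u\succeq\xi^{x,s}_u$ for all $u\ge s$.

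An \emph{arrow path} is defined like a $1$-path but ignores death marks. For a weight function $w\ge0$, summing over the arrow paths on $[0,u]$ that start at $o$ gives
\begin{equation}\label{eq:weight}
\E\sum_\gamma\ \prod_{s\text{ jump time of }\gamma}w(s)=\exp\Big(2d\lambda_1\int_0^uw(s)\,ds\Big).
\end{equation}
With $w\equiv e$ and $M=2de\lambda_1+1$, we get
\begin{equation}\label{eq:speed}
\P(\text{some arrow path on $[0,u]$ starting at $o$ has at least $Mu$ jumps})\le e^{-u}.
\end{equation}
The same bound holds for paths ending at $o$. In particular, $D_i\subset B(M)$.

Let $\tau_i^A$ be the lifetime of the ordinary contact process with rate $\lambda_i$ started from $A$. By \cite[Theorem I.2.30]{Lig99} and duality,
\begin{equation}\label{eq:life}
\P(u<\tau^{\{o\}}_i<\infty)\le Ce^{-cu},\qquad\P(\zeta^i_s\cap A=\emptyset)\le\P(\tau^A_i<\infty)\le e^{-c\#A}.
\end{equation}
The first bound is uniform for $\lambda_i$ in compact subsets of $(\lambda_c,\infty)$ \cite[Proposition 5]{GM12}. Define the \emph{$i$-depth} of $(x,s)$ as the supremum of the durations of $i$-paths ending there. It has the law of $\tau_i^{\{o\}}$. A point of $\{o\}\times[0,1]$ with finite depth at least $u>1$ is reached from a point at time $0$ with finite depth at least $u-1$. Hence \eqref{eq:speed} and \eqref{eq:life} give
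\begin{equation}\label{eq:depth}
\P(\text{some point of $\{o\}\times[0,1]$ has $i$-depth in $[u,\infty)$})\le Ce^{-cu}.
\end{equation}
The large deviation bounds of \cite{GM14} for hitting and coupling times give, for each $\eps>0$,
\begin{equation}\label{eq:LD}
\P\big(\zeta^{i,o}\text{ survives, and }\zeta_s^i\cap(1-\eps)sD_i\not\subset\zeta^{i,o}_s\text{ for some }s\ge u\big)\le Ce^{-cu}.
\end{equation}

Finally, we use the proposition that opens Section 3 of \cite{MBV19}. It provides $\beta>0$ such that, for $s>r>\ell>0$ and $|x-y|\le\beta(s-r)$, the following holds with probability at least $1-Ce^{-c\ell}$. Either $x\notin\zeta^2_s$, or $(x,s)$ is reached by a free selective infection path from a point of $\zeta^2$ in $B(y,\ell)\times[r-\ell,r]$. All we need about such a path is that its endpoint is of type 1 whenever its starting point is \cite[Section 2.2]{MBV19}. Define
\[
Q(y,r,\ell)=\{\xi_u=1\text{ on }\zeta^2_u\cap B(y,\ell)\text{ for all }u\in[r-\ell,r]\}.
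\]
Then $\P(Q(y,r,\ell),\ \xi_s(x)=2)\le Ce^{-c\ell}$ for every initial configuration. An individual lives for another unit of time with probability $e^{-1}$, so the strong Markov property yields
\begin{equation}\label{eq:MBV}
\P\big(Q(y,r,\ell),\ \xi_u(x)=2\text{ for some }u\in[s-1,s]\big)\le Ce^{-c\ell}
\end{equation}
whenever $r>\ell$, $s\ge r+1$ and $|x-y|\le\beta(s-r)$.

\begin{lemma}\label{lem:step}
Fix $i\in\{1,2\}$ and $\eps\in(0,1)$. Let $x\in\Zd$, $s\ge0$ and $h\ge1$. Outside an event of probability negligible in $h$, uniformly in $x$ and $s$, the following holds. For all $u\in[h,3h]$, each site of $\zeta^i_{s+u}\cap(x+(1-\eps)uD_i)$ is reached at time $s+u$ by an $i$-path that starts in $\zeta^2_s\cap B(x,\sqrt h)$ at time $s$ and stays in $B(x,4Mh)$.
\end{lemma}

\begin{proof}
The ball $B(x,\sqrt h)$ contains $\lfloor h^{1/4}\rfloor$ disjoint sets of $\lfloor h^{1/4}\rfloor$ sites. By \eqref{eq:life}, up to a negligible probability, all of them meet $\zeta^2_s$, and some $y\in\zeta^2_s\cap B(x,\sqrt h)$ starts an infinite $i$-path at time $s$. Now apply \eqref{eq:LD} with $\eps/2$, and \eqref{eq:speed} with $u=3h$, to all points of $B(x,\sqrt h)\times\{s\}$.
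\end{proof}

\subsection{Linear bounds}
For the rest of this section, $\xi=\xi^{o,0}$ and $\tau$ is the extinction time of type 1. Let
\[
t^+(x)=\max\big(t(x),\ \sup\{s\ge0:x\in\zeta^1_s,\ \xi_s(x)\ne1\}\big),
\]
with $\sup\emptyset=0$. After time $t^+(x)$, the site $x$ has been hit and remains saturated.

\begin{lemma}\label{lem:linear}
There is $\alpha>0$ such that $\P(u<\tau<\infty)$ and $\sup_x\oP(t^+(x)>|x|/\alpha+u)$ are negligible in $u$.
\end{lemma}

\begin{proof}
Put $b=\min(1,\beta/2)$. For the process started with type 1 on $B(m)$ and type 2 elsewhere, let $F$ be the first time $u$ at which $B(bu)$ contains type 2. If $F\ge u\ge4$, then $Q(o,u/2,bu/4)$ occurs, by (G2). Apply \eqref{eq:MBV} with $s=u+1$ to all $x\in B(b(u+1))$, and sum over unit time intervals. This gives
\[
\P(u\le F<\infty)\le Ce^{-cu},
\]
uniformly in $m$. For fixed $u$, we have $\P(F<u)\to0$ as $m\to\infty$. We may therefore fix $m$ with $\P(F=\infty)\ge1/2$.

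We now perform trials in $\xi$, the first one at time $0$. A trial that starts at time $s$ picks a type 1 site $x$. It fails at time $s+1$ unless type 1 fills $B(x,m)$ at that time. Otherwise it fails at time $s+1+F$, where $F$ is computed from the construction seen from $(x,s+1)$; if $F=\infty$, it succeeds. After a failure a new trial starts, unless type 1 is extinct. Given the past, the success probability is bounded below and the duration of a failed trial has an exponential tail. So the total duration $\Theta$ of the failed trials has an exponential tail.

By (G3), a success produces a cone that is forever free of type 2. By (G2), the points of $\zeta^2$ in this cone are of type 1, so type 1 survives. Thus $\tau\le\Theta$ on $\{\tau<\infty\}$, which proves the first claim.

On $S_1$, outside an event of probability $Ce^{-cn}$, the successful trial starts before time $\delta n$ and inside $B(M\delta n)$. For a small fixed $\delta$, it follows that $B(bs/2)$ contains no type 2 at any time $s\ge n$. Apply Lemma~\ref{lem:step} with $i=1$, $\eps=1/2$, $x=o$, $s=n$ and $h=bn/(8M)$. The paths it provides start at type 1 individuals and never meet type 2. Hence type 1 saturates $\frac u2D_1$ at time $n+u$ for all $u\in[h,3h]$. A union bound over integers $n$ shows that, for some $\alpha>0$,
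\[
\oP(\text{type 1 fails to saturate $B(\alpha s)$ at some time }s\ge u/2)
\]
is negligible in $u$.

It remains to check that $x\in\zeta_s^1$ for some $s\in[|x|/\alpha+u/2,|x|/\alpha+u]$. Run the dual process backwards from $x$ at the upper end of this interval, and restart it from $x$ whenever it dies. By \eqref{eq:life}, a dual that survives forever is started within the interval, except with probability $Ce^{-cu}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:regen}]
If $|z|\le n^3$, take $G=S_1$ and $(Z,U)=(o,0)$. Otherwise, as in \cite{HHV18}, we use nested balls around $z$, with radii $r_j=(n+1-j)n^2$ for $1\le j\le n$. Let $U_j$ be the first time that type 1 enters $B(z,r_j)$, and let $Z_j$ be the site at which it does so. Let $V_j$ be the time at which type 1 dies out in $\xi^{Z_j,U_j}$. Define
\[
G_j=\{U_j<\infty,\ V_k<U_{k+1}\text{ for all }k<j\},\qquad G=\bigcup_{j=1}^n\big(G_j\cap\{V_j=\infty\}\big).
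\]
The union is disjoint, and on its $j$th member we set $(Z,U)=(Z_j,U_j)$. The event $G_j$ is determined at the stopping time $U_j$. So the strong Markov property gives the asserted law and independence, and $G\subset S_1$ by (G3).

On $S_1$, all $U_j$ are finite by Lemma~\ref{lem:linear}. Considering the largest $j$ for which $G_j$ occurs, we find
\[
\P(S_1\setminus G)\le\P(G_n,\ V_n<\infty)+\sum_{j<n}\P(U_{j+1}\le V_j<\infty).
\]
The first term is at most $(1-\rho)^n$. In the $j$th summand, either $n<V_j-U_j<\infty$ or $U_{j+1}\le U_j+n$. The former has negligible probability by Lemma~\ref{lem:linear}. In the latter case, the line of descent of $(Z_{j+1},U_{j+1})$ makes at least $n^2$ jumps during $[U_j,U_j+n]$ and ends in $B(z,n^3)$. For $n\ge M$, this has probability at most $Cn^{3d}e^{-n}$ by \eqref{eq:speed}.
\end{proof}

\section{Proof of Theorem~\ref{thm:shape}}\label{sec:shape}

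Proposition~\ref{prop:regen} implies that hitting times are roughly Lipschitz and roughly subadditive in law. We turn this into almost sure convergence by the variance argument of Kesten and Hammersley; see \cite{Ham74}. Norms $\|\cdot\|_p$ refer to $\oP$.

\begin{lemma}\label{lem:sub}
There is $C_1$ such that, uniformly over $N\ge1$ and $y,z\in\Zd\cap B(N)$,
\begin{equation}\label{eq:lip}
\oP\big(t^+(y)>t(z)+|y-z|/\alpha+C_1\sqrt N\big)\quad\text{is negligible in }N.
\end{equation}
Moreover, if $\tilde t(y)$ is an independent copy of $t(y)$, then
\begin{equation}\label{eq:sub}
\|t(z+y)\|_p\le\|t(z)+\tilde t(y)\|_p+C\sqrt N,\qquad p=1,2.
\end{equation}
\end{lemma}

\begin{proof}
Use Proposition~\ref{prop:regen} with $n=\lfloor N^{1/6}\rfloor$. Let $\hat t$ and $\hat t^+$ be computed from the construction seen from $(Z,U)$. By (G3), on $G$,
\[
t(v)\le U+\hat t(v-Z),\qquad t^+(v)\le U+\hat t^+(v-Z),\qquad v\in\Zd.
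\]
Since $U\le t(z)$ and $|y-Z|\le|y-z|+\sqrt N$, Lemma~\ref{lem:linear} gives \eqref{eq:lip}.

Next, apply \eqref{eq:lip} with $2N$ to the shifted construction, conditionally on $Z$. It shows that $\hat t(y+z-Z)\le\hat t(y)+C\sqrt N$, and thus
\[
t(z+y)\le(U+\hat t(y))\mathbf 1_G+C\sqrt N,
\]
outside an event of negligible probability. This event contributes a bounded amount to the $L^p$-norm, because $\|t(z+y)\|_4\le CN$ by Lemma~\ref{lem:linear}. Given $G$, the variable $\hat t(y)$ has the law of $t(y)$ and is independent of $U$. We may therefore replace it by $\tilde t(y)$, and then bound $U$ by $t(z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
\emph{Step 1: the process $\xi^{o,0}$.} Fix $x\in\Zd$ and put $Y_k=2^{-k}t(2^kx)$. By \eqref{eq:sub}, $\oE Y_{k+1}\le\oE Y_k+C_x2^{-k/2}$. Hence $\oE Y_k$ converges to a limit $\mu(x)$. The function $\mu$ is symmetric, satisfies $\mu(2x)=2\mu(x)$, and is subadditive by \eqref{eq:sub}. For $1\le m\le2^k$ we have $2^k\mu(x)\le\mu(mx)+(2^k-m)\mu(x)$, whence $\mu(mx)=m\mu(x)$. Also $\mu(x)\ge|x|/M$ by \eqref{eq:speed}. So $\mu$ extends to a norm on $\R^d$, and we let $D_{12}$ be its unit ball.

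The $Y_k$ are bounded in $L^2$ by Lemma~\ref{lem:linear}. Squaring \eqref{eq:sub} for $p=2$ therefore gives
\[
\oE Y_{k+1}^2\le\oE Y_k^2-\tfrac12\operatorname{Var}(Y_k)+C_x2^{-k/2}.
\]
The variances are thus summable, and $Y_k\to\mu(x)$ almost surely.

Fix an integer $m$. Every $y\in\Zd$ with $|y|\ge m$ lies within distance $d|y|/m$ of a point $2^kx$ with $x\in\Zd\cap B(2m+d)$. By Borel--Cantelli, for all large $N$ the event in \eqref{eq:lip} occurs for no pair of sites in $B(N)$. Use this for $y$ and $2^kx$, in both orders, and let $m\to\infty$. We obtain
\[
\lim_{|y|\to\infty}\frac{t(y)}{\mu(y)}=\lim_{|y|\to\infty}\frac{t^+(y)}{\mu(y)}=1\qquad\oP\text{-almost surely}.
\]
The first limit gives (ii) and the second gives (i).

\emph{Step 2: assertion (i) in general.} Let $E$ be the event that, for some $x\in\Zd$ and some integer $s\ge0$, we have $\xi_s(x)=1$ and type 1 survives in $\xi^{x,s}$. On $S_1$, the conditional probability of $E$ given the past is at least $\rho$ at all integer times. By L\'evy's zero--one law, $E$ occurs almost surely on $S_1$. Now (i) follows from (G3) and Step 1 applied to $\xi^{x,s}$.

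\emph{Step 3: assertion (ii) for invasion configurations.} If $\xi_0=2$ outside a finite set, then $\xi_1^{o,0}\succeq\xi_0$ with positive probability. So (ii) follows from Step 1, (G3) and the Markov property.

In the remaining case, we may take $\xi_0$ to have type 1 on a finite set $A$, and type 2 at those $x\notin A$ for which $(x,0)$ has infinite $2$-depth. Let $\xi'_0$ agree with $\xi_0$ on $B(R)$ and equal $2$ elsewhere. It suffices to show that $\xi$ and $\xi'$ have the same type 1 individuals at all times, with probability tending to $1$ as $R\to\infty$. Put $r_t=R/4+Mt$. With probability tending to $1$, the following statements hold for all $t\ge0$.
\begin{enumerate}
\item[(a)] All $1$-paths from $A\times\{0\}$ are in $B(r_t-2)$ at time $t$.
\item[(b)] Every point of $B(r_t)\times\{t\}$ reached by a $2$-path from $B(R)^c\times\{0\}$ has infinite $2$-depth.
\end{enumerate}
Indeed, \eqref{eq:speed} gives (a), as well as (b) for $t\le R/(4M)$. For larger $t$, (b) follows from \eqref{eq:depth}.

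A first disagreement between $\xi_t$ and $\xi'_t$ in $B(r_t)$ would have to occur at a site $y$ with $|y|>r_t-2$. By (a), no path into $(y,t)$ meets type 1. So in either process $y$ is of type 2 if a $2$-path leads to $(y,t)$ from an initial type 2 individual, and it is empty otherwise. By (a) and (b), this condition is the same for both processes. Hence they agree on $B(r_t)$ for all $t$, and this ball contains all type 1 individuals.
\end{proof}

\section{Proof of Proposition~\ref{prop:weak}}\label{sec:weak}

In an ordinary contact process started from full occupancy, lines of descent have speed zero. When $\lambda_2$ is close to $\lambda_1$, we show that a type 1 line of descent follows such a line during most time intervals of a fixed large length. The remaining intervals are too few to carry it far.

For $r>0$, let $\gamma^r$ be the line of descent of $(o,0)$ in the ordinary contact process with rate $\lambda_1$ started from $\Zd$ at time $-r$. It is defined if $(o,0)$ is occupied. We will use the following observation twice: a $1$-path that starts at an occupied site and jumps only onto empty sites is a piece of the line of descent of its endpoint. The renewal argument in the next proof goes back to \cite{Neu92}.

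\begin{lemma}\label{lem:neutral}
For each $\delta>0$, the probability that $\gamma^{2T}$ is defined and $|\gamma^{2T}(-T)|>\delta T$ is negligible in $T$.
\end{lemma}

\begin{proof}
By \eqref{eq:life}, we may condition on $(o,0)$ having infinite $1$-depth. Write $p_r=(\gamma^r(-r),-r)$. If $p_r$ has infinite $1$-depth, then $\gamma^{r'}$ extends $\gamma^r$ for all $r'>r$. This follows from the observation above, since the process started at time $-r'$ occupies $p_r$ and is contained in the one started at time $-r$.

Put $r_1=1$. If $p_{r_j}$ has finite depth, let $r_{j+1}$ be the least integer $r>r_j$ such that $p_{r_j}$ is not reached from time $-r$. The $r_j$ are stopping times for the reversed construction. Before conditioning, each trial succeeds with the same positive probability, and failed trials have durations with exponential tails. So the procedure stops at a point $(X_1,-R_1)$ of infinite depth, where $R_1\ge1$ has an exponential tail. The vector $X_1$ is symmetric, and it has an exponential tail by \eqref{eq:speed}. The construction below this point is independent of $(X_1,R_1)$ and again has the conditioned law.

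Iterating gives i.i.d.\ pairs $(X_j,R_j)$, and $\gamma^{2T}$ visits $(\sum_{j\le m}X_j,-\sum_{j\le m}R_j)$ as long as $\sum_{j\le m}R_j\le2T$. Up to a negligible probability, $|\sum_{j\le m}X_j|\le\delta T/2$ for all $m\le T$, and each of the first $\lceil T\rceil+1$ steps lasts at most $\sqrt T$ and involves at most $M\sqrt T$ jumps. The claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weak}]
Fix $\delta\in(0,1/2)$, let $\lambda_2\ge(\lambda_c+\lambda_1)/2$, and let $T\ge1$ be large. For $z\in\Zd$ and $k\ge1$, put $W=B(Tz,T^2)$. Let $\tilde\zeta$ be the ordinary contact process with rate $\lambda_1$ started from $\Zd$ at time $(k-1)T$. Let $F(z,k,0)$ be the event that one of the following happens.
\begin{enumerate}
\item[(a)] A selective arrow enters $W$ during $[(k-1)T,(k+1)T]$.
\item[(b)] An arrow path on this time interval visits $W$ and has more than $4MT$ jumps.
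\item[(c)] In $\tilde\zeta$, the line of descent of some point of $W\times\{(k+1)T\}$ has displacement larger than $\delta T$ between times $kT$ and $(k+1)T$.
\end{enumerate}
For $j\ge1$, let $F(z,k,j)$ be the event that some point of $W\times[kT,(k+1)T]$ has $2$-depth in $[jT,(j+1)T)$. Call $(z,k)$ \emph{bad} if $F(z,k,j)$ occurs for some $j\ge0$.

The event $F(z,k,j)$ depends only on the time interval $[(k-j-1)T,(k+1)T]$. Let $p\in(0,1/4)$. By \eqref{eq:speed}, \eqref{eq:depth} and Lemma~\ref{lem:neutral}, we can fix $T$ such that, for all $\lambda_2$ close enough to $\lambda_1$,
\[
\P(F(z,k,j))\le p^{j+1},\qquad j\ge0.
\]

Let $\gamma$ be the line of descent of a type 1 individual of $\xi^{o,0}$ at time $nT$. Define $z_k\in\Zd$ by $\gamma(kT)\in Tz_k+[0,T)^d$. We claim that
\begin{equation}\label{eq:slow}
|\gamma((k+1)T)-\gamma(kT)|\le\delta T\quad\text{if $1\le k<n$ and $(z_k,k)$ is not bad}.
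\end{equation}
Suppose that $\gamma$ jumps at a time $u\in(kT,(k+1)T]$ onto a site $y\in\tilde\zeta_{u-}$. As (b) fails, both $\gamma$ and any $1$-path from time $(k-1)T$ to $(y,u-)$ stay in $W$ during this period. As (a) fails, the latter is a $2$-path. So just before time $u$, the site $y$ has $2$-depth at least $T$, and hence infinite $2$-depth. By (G2), $y$ is then occupied in $\xi^{o,0}$, contrary to (G1). Thus $\gamma$ lies in $\tilde\zeta$ and, on $(kT,(k+1)T]$, jumps only onto sites that are empty in $\tilde\zeta$. It is therefore a line of descent of $\tilde\zeta$ there, and \eqref{eq:slow} holds because (c) fails.

Next fix a deterministic sequence $(z_k)_{k<n}$, and suppose that at least $\delta n$ of the pairs $(z_k,k)$ are bad. Take the largest bad index $k_1$, and $j_1$ such that $F(z_{k_1},k_1,j_1)$ occurs. Then take the largest bad index $k_2\le k_1-j_1-2$, and continue in this way. The selected events depend on non-overlapping time intervals. Every bad index lies in one of the intervals $[k_l-j_l-1,k_l]$, so $\sum_l(j_l+1)\ge\delta n/2$. Summing over the possible selections bounds the probability by
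\[
p^{\delta n/4}\Big(1+\sum_{j\ge0}p^{(j+1)/2}\Big)^n\le2^np^{\delta n/4}.
\]
Paths from $o$ with at most $MnT$ jumps satisfy $\sum_k|z_{k+1}-z_k|\le(M+d)n$. They produce at most $K^n$ sequences, where $K$ depends only on $d$ and $\lambda_1$. Choose $p$ with $2Kp^{\delta/4}<1$. Then almost surely, for all large $n$, every line $\gamma$ as above has displacement at most $\delta T$ in all but at most $2\delta n$ of the $n$ time intervals.

Let $J$ be a union of at most $2\delta n$ of these intervals. With $w=1/\delta$ on $J$ and $w=1$ on the rest of $[0,nT]$, the right-hand side of \eqref{eq:weight} is at most $\exp(6d\lambda_1nT)$. There are at most $e^{nT}$ choices of $J$. By Markov's inequality, except with probability $e^{-nT}$, no path from $(o,0)$ has more than $(6d\lambda_1+2)nT/\log(1/\delta)$ jumps in any such $J$. Together with Theorem~\ref{thm:shape}, this shows that
\[
D_{12}\subset B\Big(\delta+\frac{6d\lambda_1+2}{\log(1/\delta)}\Big)
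\]
for all $\lambda_2$ close enough to $\lambda_1$. Since $\delta$ is arbitrary, the proof is complete.
\end{proof}

\section{Proof of Theorem~\ref{thm:mutual}}\label{sec:mutual}

\subsection{Reduction to a comparison of shapes}
We deduce the theorem from the following two lemmas and prove them afterwards.

\begin{lemma}\label{lem:crit}
Let $d\ge2$, and let $\xi_0$ have finitely many individuals and contain both types.
\begin{enumerate}
\item[(i)] If $D_{12}$ is contained in the interior of $D_2$, then $\P(S_1\cap S_2)>0$.
\item[(ii)] If $D_{12}\not\subset D_2$, then $\P(S_1\cap S_2)=0$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:fast}
If $2d\lambda_2\cosh1<d+1$, then $D_{12}\not\subset D_2$ for all large $\lambda_1$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:mutual}]
By (G3), $D_{12}$ decreases as $\lambda_2$ increases. By \eqref{eq:scaling}, $D(\lambda)$ lies in the interior of $D(\lambda')$ for $\lambda<\lambda'$. Hence Proposition~\ref{prop:weak} gives $\lambda_*<\lambda_1$. Moreover, Lemma~\ref{lem:crit}(i) applies for $\lambda_2>\lambda_*$, and Lemma~\ref{lem:crit}(ii) applies for $\lambda_2<\lambda_*$.

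For $d\ge3$, Xue \cite{Xue18} proved that $2d\lambda_c\le(2-g_d)/g_d$, where $g_d$ is the escape probability of simple random walk on $\Zd$. Since $g_d\ge g_3>0.65$, we get $2d\lambda_c\cosh1<3.3$, so \eqref{eq:cond} holds. Lemma~\ref{lem:fast} then applies to some $\lambda_2>\lambda_c$, and $\lambda_*\ge\lambda_2$ for all large $\lambda_1$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:crit}}
In both parts, one type has to spread while avoiding the region held by the other. The next lemma lets us prescribe its route. Given $i$ and $\eps$, call $f:[0,t]\to\R^d$ \emph{admissible} if $\mu_i(f(s)-f(s'))\le(1-\eps)|s-s'|$ for all $s,s'$.

\begin{lemma}\label{lem:shadow}
Fix $i\in\{1,2\}$ and $\eps\in(0,1)$. Outside an event of probability negligible in $L$, the following holds. For every $t\ge0$ and every admissible $f$ with $|f(0)|\le L$ and $f(t)\in\zeta^i_t$, there is an $i$-path $\gamma$ on $[0,t]$ with
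\[
\gamma(t)=f(t),\qquad|\gamma(s)-f(s)|\le(L+s)^{2/3}\quad\text{for all }s\le t.
\]
\end{lemma}

\begin{proof}
We may assume that $L$ is large. Set $t_0=0$, $h_k=(L+t_k)^{1/2}$ and $t_{k+1}=t_k+h_k$. We require the conclusion of Lemma~\ref{lem:step}, with $\eps/2$, $s=t_k$ and $h=h_k$, for all $k\ge0$ and all sites $x\in B(2M(L+t_k))$. We also require that arrow paths on $[0,t_1]$ ending in $B(2L)$ have at most $Mh_0$ jumps. The total failure probability is negligible in $L$.

Admissible curves are $M$-Lipschitz for $|\cdot|$. So if $t\le t_1$, any $i$-path from time $0$ to $(f(t),t)$ will do. Otherwise choose $k$ with $t_{k+1}\le t<t_{k+2}$, so that $t-t_k\in[h_k,3h_k]$. Let $x_j$ be a site nearest to $f(t_j)$. Since $f(t)\in x_k+(1-\eps/2)(t-t_k)D_i$, it is reached from some $y_k\in\zeta^i_{t_k}\cap B(x_k,\sqrt{h_k})$. In turn, $y_k\in x_{k-1}+(1-\eps/2)h_{k-1}D_i$, so we can continue backwards to time $0$. The piece of the resulting path that starts at time $t_j$ stays within distance $8Mh_j\le(L+t_j)^{2/3}$ of $f$.
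\end{proof}

Below, $w=\mu_2(e_1)$ denotes the $\mu_2$-length of a lattice edge.

\begin{proof}[Proof of Lemma~\ref{lem:crit}(i)]
Let $\xi'$ start with type 1 at $o$, type 2 on the rest of $RD_2$, and all other sites empty. Since $d\ge2$, the given initial configuration turns into a translate of $\xi'_0$ in unit time with positive probability: keep one individual of each type, let type 2 spread around type 1, and remove the surplus. So it suffices to treat $\xi'$ for one large $R$. We compare it with $\xi=\xi^{o,0}$.

Choose $a<a'<b<1$ such that $D_{12}$ lies in the interior of $aD_2$. Let $E_R$ be the event that the type 1 individuals of $\xi_t$ lie in $a(R+t)D_2$ for all $t$, and that the conclusion of Lemma~\ref{lem:shadow} holds with $i=2$, $\eps=1-b$ and $L=MR$. By Theorem~\ref{thm:shape}, $\P(E_R)\to1$ as $R\to\infty$. We claim that on $E_R$, for large $R$,
\begin{equation}\label{eq:agree}
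\xi_t=\xi_t'\quad\text{on }b(R+t)D_2\text{ for all }t\ge0.
\end{equation}

Suppose that \eqref{eq:agree} first fails at time $t$, at a site $y$. Then $y$ belongs to the layer
\[
\Gamma_t=\{y\in\Zd:b(R+t)-w\le\mu_2(y)\le b(R+t)\},
\]
since otherwise the processes agreed at $y$ and all its neighbours just before time $t$. Before time $t$, the two processes have the same type 1 individuals. So at all times $s\le t$, neither has type 1 outside $a'(R+s)D_2$.

If $y\notin\zeta^2_t$, then $y$ is empty in both processes. If $y\in\zeta^2_t$, apply Lemma~\ref{lem:shadow} to the admissible curve $f(s)=y(R+s)/(R+t)$. For large $R$, the resulting $2$-path starts in $RD_2$ and stays outside $a'(R+s)D_2$. By (G2), $y$ is of type 2 in both processes. This contradiction proves \eqref{eq:agree}.

The same argument shows that on $E_R$, type 2 saturates $\Gamma_t$ in $\xi'$ at every time $t$. As $\#\Gamma_t\to\infty$, \eqref{eq:life} implies that type 2 survives almost surely on $E_R$. Type 1 survives in $\xi'$ whenever it does in $\xi$. Hence both types survive with probability at least $\rho-\P(E_R^c)$, which is positive for large $R$.
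\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:crit}(ii)]
By \eqref{eq:scaling}, $\mu_1\le\kappa\mu_2$ with $\kappa=\lambda_2/\lambda_1<1$. Choose $v\in\R^d$ and $\eps\in(0,1/4)$ such that
\[
\mu_2(v)=1,\qquad(1+4\eps)v\in D_{12},\qquad\kappa(1+4\eps)<1-\eps.
\]
We argue almost surely on $S_1$. By \eqref{eq:oneshape}, type 2 is contained in $(1+\eps)sD_2$ at all large times $s$. We first show that, at all large times $t$,
\begin{equation}\label{eq:ring}
\text{type 1 saturates }\{y:(1+2\eps)t\le\mu_2(y)\le(1+3\eps)t\}.
\end{equation}

Since $d\ge2$, there is $\Lambda<\infty$ such that any two points of $\partial D_2$ are joined by a curve in $\partial D_2$ of $\mu_2$-length at most $\Lambda$. Put $K=e^{2\Lambda/\eps}$. Let $y\in\zeta_t^1$ with $r=\mu_2(y)/t\in[1+2\eps,1+3\eps]$. By the choice of $K$, there is a Lipschitz curve $g:[t/K,t]\to\partial D_2$ from $v$ to $y/\mu_2(y)$ with $\mu_2(g'(s))\le\eps/(2s)$. Set $f(s)=rsg(s)$ on $[t/K,t]$, and let $f$ be constant on $[0,t/K]$. Then
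\[
\mu_1(f')\le\kappa r(1+\eps/2)\le\kappa(1+4\eps)<1-\eps,
\]
so $f$ is admissible for $i=1$.

By Borel--Cantelli, the conclusion of Lemma~\ref{lem:shadow} holds for all large integers $L$. Taking $L=\lceil2Mt\rceil$ gives a $1$-path from time $0$ to $(y,t)$ within distance $Ct^{2/3}$ of $f$. The point $rv$ lies in the interior of $D_{12}$, uniformly in $r$. So by Theorem~\ref{thm:shape}(i), the path is occupied by type 1 at time $t/K$. At later times $s$ it stays outside $(1+\eps)sD_2$. Now (G2) gives $\xi_t(y)=1$, which proves \eqref{eq:ring}.

For integers $n$, let
\[
\Sigma_n=\{y\in\Zd:|\mu_2(y)-(1+5\eps/2)n|\le w\}.
\]
By \eqref{eq:ring}, $Q(y,n,\sqrt n)$ occurs for all $y\in\Sigma_n$ once $n$ is large. Apply \eqref{eq:MBV} to all $y\in\Sigma_n$, all integers $s\in[n+1,n^2]$ and all $x\in B(y,\beta(s-n))$. These are polynomially many events, each of probability at most $Ce^{-c\sqrt n}$, so for large $n$ none of them occurs. Taking $x=y$ shows that type 2 does not visit $\Sigma_n$ during $[n,n^2]$. It therefore remains in the region enclosed by $\Sigma_n$. Taking $s=n^2$ shows that this region contains no type 2 at time $n^2$. Hence type 2 dies out.
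\end{proof}

\subsection{Proof of Lemma~\ref{lem:fast}}
When $\lambda_1$ is large, type 1 takes an adjacent site almost as soon as its occupant dies. We compare the resulting speed with that of type 2 in the direction $\mathbf e=(1,\dots,1)$.

\begin{proof}[Proof of Lemma~\ref{lem:fast}]
Domination by a branching random walk gives
\[
\E\sum_{x\in\zeta^{2,o}_t}\exp(x\cdot\mathbf e)\le\exp\big(t(2d\lambda_2\cosh1-1)\big).
\]
Hence $x\cdot\mathbf e\le2d\lambda_2\cosh1-1<d$ on $D_2$. It therefore suffices to show, for each $\eps\in(0,1)$, that $\frac{1-\eps}{1+\eps}\mathbf e\in D_{12}$ for large $\lambda_1$.

Let $L$ be a large integer, $T=(1+\eps)L$ and $W=B(2dL)$. Consider the following events.
\begin{enumerate}
\item[(a)] Each of the four sites $\pm L\mathbf e$, $\pm L\mathbf e+e_1$ is joined to $o$ by a lattice path in $W$ whose sites after $o$ carry death marks at increasing times in $(0,T)$.
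\item[(b)] After each death mark in $W\times[0,T]$, its site receives selective arrows from all its neighbours before time $T$, before the next death mark in $W$, and before the next common arrow into $W$.
\end{enumerate}
The probability of (a) tends to $1$ as $L\to\infty$. To see this, move repeatedly from the current site $x$ to whichever of $x+e_1,\dots,x+e_d$ receives the next death mark. This walk has velocity $\mathbf e$, so at time $L$ it is within distance $o(L)$ of $L\mathbf e$ with high probability. A shortest lattice path then covers the remaining distance in time $o(L)$. The opposite direction is symmetric. For fixed $L$ and $\lambda_2$, the probability of (b) tends to $1$ as $\lambda_1\to\infty$.

On (b), a connected set of at least two type 1 sites in $W$ regains each site that it loses, and it gains each adjacent site of $W$ after the next death mark there. So if (a) and (b) occur and $\{o,e_1\}$ is of type 1 at time $0$, then both pairs $\pm L\mathbf e+\{o,e_1\}$ are of type 1 at time $T$.

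For $k+j$ even, call $(k,j)$ open if the translates of (a) and (b) by $(kL\mathbf e,jT)$ occur. This field has a range of dependence bounded in terms of $d$, and its density can be made arbitrarily close to $1$. By \cite{LSS97}, it dominates independent oriented percolation with density arbitrarily close to $1$, whose right edge speed is then larger than $1-\eps$; see \cite{Dur84}. Start with type 1 on $\{o,e_1\}$ and type 2 elsewhere. With positive probability, for all large $j$ there is a type 1 individual at $(kL\mathbf e,jT)$ for some $k\ge(1-\eps)j$. Theorem~\ref{thm:shape}(ii) now gives $\frac{1-\eps}{1+\eps}\mathbf e\in D_{12}$.
\end{proof}

\end{document}
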